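\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newtheorem{Lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}

\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\def\Hy{\mathbb{H}}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\Qb{\overline{\mathbb{Q}}}
\def\Gm{\mathbb{G}_{\mathrm m}}

\begin{document}
\title{\textbf{On fields of definition of Kleinian groups of bounded covolume}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the degree of the field of definition of any Kleinian group of
covolume at most $V$ is bounded by a constant $C(V)$ times the number of complex
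places of that field, and that there are only finitely many quasi-arithmetic
Kleinian groups of covolume at most $V$. This extends Borel's finiteness theorem
beyond arithmetic groups and answers a question of Bogachev and Douba.
\end{abstract}

\section{Introduction}

In \cite{Be}, Belolipetsky proved that the real field of definition of an
arithmetic Kleinian reflection group has degree at most $35$. He and Linowitz
later lowered the bound to $9$ \cite{BL}. The argument has two halves. One is
Agol's upper bound for the covolume \cite{A1}. The other is the principle that
the covolume of an arithmetic Kleinian group controls its field, which comes from
the volume formula of Borel \cite{Bo} and was made explicit by Chinburg and
Friedman \cite{CF}. The same principle underlies Borel's theorem that there are
only finitely many arithmetic Kleinian groups of bounded covolume.

For non-arithmetic groups there is no such formula, and Dehn filling produces
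infinitely many groups of bounded covolume. The situation has been unclear even
for Vinberg's quasi-arithmetic groups \cite{V}, which satisfy all the conditions
of arithmeticity except the integrality of traces. Their covolumes are rational
multiples of arithmetic ones \cite{E}, but this gives no lower bound, and they
can have arbitrarily short geodesics over a fixed field \cite{A2}. Bogachev and
Douba \cite[Sec.~1]{BD} asked whether only finitely many Dehn fillings of a
cusped hyperbolic $3$-orbifold are quasi-arithmetic. Finiteness has been checked
for the L\"obell polyhedra \cite{BD} and for Coxeter prisms \cite{BY}.

Here we find a form of the principle which holds for all Kleinian groups of finite
covolume: the covolume controls the \emph{proportion of complex places} of the
field. We deduce that bounds on the covolume and on the number of complex places
leave only finitely many groups. The case of one complex place gives Borel's
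theorem for quasi-arithmetic groups and a positive answer to the question above.

The closest earlier result is the theorem of Jeon \cite{J} that there are only
finitely many hyperbolic $3$-manifolds of bounded volume and bounded trace field
degree. For fillings of a one-cusped manifold it goes back to Hodgson (see
\cite{LR}, and \cite{GJ} for the growth of the degree). Our theorem replaces the
degree by the number of complex places.

The idea is to show that a definite proportion of the Galois conjugates of a long
Dehn filling lie close to the complete structure of the unfilled orbifold. We get
this from the equidistribution theorem of Yuan and Zhang \cite{YZ}, applied to a
height attached to the limits of the filling slopes. The use of heights for Dehn
fillings is taken from Jeon, and the way we bound them follows Habegger \cite{H}.
The use of equidistribution to rule out totally real points goes back to Szpiro,
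Ullmo and Zhang \cite{SUZ}.

\section{Preliminaries}

By a \emph{lattice} we mean a discrete subgroup $\Gamma$ of $\PSL(2,\C)$ whose
covolume $\mu(\Gamma)$ is finite. Lattices are counted up to conjugacy. The
\emph{field of definition} of $\Gamma$ is its invariant trace field $k$. This is a
non-real number field which contains $\tr^2\gamma$ for every $\gamma\in\Gamma$
\cite[Ch.~3]{MR}. We denote its degree by $n_k$ and the number of its complex
places by $r_2(k)$.

The lattice is \emph{quasi-arithmetic} if $r_2(k)=1$ and its invariant quaternion
algebra is ramified at all real places. It is arithmetic if, in addition, its
traces are algebraic integers \cite[Th.~8.3.2]{MR}. Adapting a notion which Emery
and Mila \cite{EM} introduced to cover gluings of arithmetic pieces, we call
$\Gamma$ \emph{pseudo-arithmetic} if
\begin{equation}\label{eq:pseudo}
k\subset E(\sqrt{a_1},\dots,\sqrt{a_r}),\qquad r\ge0,
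\end{equation}
where $E$ is a number field with exactly one complex place and the $a_i\in E$ are
positive at all real places of $E$. Quasi-arithmetic lattices are
pseudo-arithmetic.

We shall use four known results.

\medskip\noindent
\textbf{(A)} (J\o rgensen and Thurston \cite[Ch.~5]{T}; Dunbar and Meyerhoff
\cite{DM} for groups with torsion.) Let $\Gamma_1,\Gamma_2,\dots$ be pairwise
non-conjugate lattices of bounded covolume. After passing to a subsequence and
conjugating, there exist a lattice $\Gamma_0$ and surjective homomorphisms
$\rho_i\colon\Gamma_0\to\Gamma_i$ which converge to the inclusion
$\rho_0\colon\Gamma_0\to\PSL(2,\C)$.

\medskip\noindent
\textbf{(B)} (Local rigidity of Weil and Garland, see \cite[Ch.~8]{K}.) If a
representation of a lattice $\Gamma_0$ in $\PSL(2,\C)$ is close enough to the
inclusion and sends parabolic elements to parabolic elements, then it is conjugate
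to the inclusion.

\medskip\noindent
\textbf{(C)} (Yuan and Zhang \cite[Secs.~5.2--5.4]{YZ}.) Let $Y$ be a
geometrically irreducible quasi-projective variety of dimension $m\ge1$ over a
non-real number field $F\subset\C$. A sequence in $Y(\Qb)$ is \emph{generic} if
every proper closed subvariety contains only finitely many of its terms. Let
$\overline D$ be a nef adelic divisor on $Y$ whose geometric self-intersection
number $\deg D$ is positive.
\begin{enumerate}
\item[(i)] For every adelic divisor $\overline H$ on $Y$ there are $c_1,c_2>0$
such that $h_{\overline D}\ge c_1h_{\overline H}-c_2$ on the algebraic points of
a non-empty Zariski open subset of $Y$.
\item[(ii)] If $(y_i)$ is generic and $h_{\overline D}(y_i)\to0$, then the
$\Gal(\Qb/F)$-orbits of the $y_i$ equidistribute in $Y(\C)$ with respect to the
measure $c_1(\overline D)^m/\deg D$.
\end{enumerate}
Part (i) is the height inequality of \cite{YZ}; it applies because a nef divisor
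of positive degree is big. Part (ii) is their equidistribution theorem. Its
hypothesis $h_{\overline D}(y_i)\to h_{\overline D}(Y)$ holds because nefness and
the fundamental inequality give
$0\le h_{\overline D}(Y)\le\liminf h_{\overline D}(y_i)$.

\medskip\noindent
\textbf{(D)} (Bombieri and Zannier \cite[Th.~2]{BZ}.) For every prime $p$ and
every $e$ there is $\varepsilon>0$ such that only finitely many algebraic numbers
of Weil height less than $\varepsilon$ lie in number fields whose local degrees at
$p$ are all at most $e$. (These fields generate a Galois extension of $\Q$ with
finite local degree at $p$, since $\Q_p$ has finitely many extensions of degree at
most $e$.)

\section{Results}

\begin{Theorem}\label{th1}
For every $V>0$ there is a constant $C(V)$ such that the field of definition $k$
of any lattice $\Gamma<\PSL(2,\C)$ with $\mu(\Gamma)\le V$ satisfies
\begin{equation}\label{eq:main}
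n_k\le C(V)\,r_2(k).
\end{equation}
Moreover, for every $e$ and every prime $p$, each of the following conditions is
satisfied by only finitely many lattices of covolume at most $V$:
\begin{enumerate}
\item[\rm(a)] $k$ has at most $e$ complex places;
\item[\rm(b)] all local degrees of $k$ at $p$ are at most $e$.
\end{enumerate}
\end{Theorem}

\begin{Corollary}\label{cor1}
There are only finitely many pseudo-arithmetic lattices of covolume at most $V$.
In particular, up to isometry, only finitely many hyperbolic Dehn fillings of a
finite-volume hyperbolic $3$-orbifold are quasi-arithmetic.
\end{Corollary}

\begin{Corollary}\label{cor2}
For every $N$ there are only finitely many quasi-arithmetic, or even
pseudo-arithmetic, Coxeter polyhedra in $\Hy^3$ with at most $N$ faces.
\end{Corollary}

Inequality \eqref{eq:main} comes from a more precise statement. A representation
$\rho$ whose image is a lattice can be conjugated to have algebraic entries. Hence
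its Galois conjugates $\rho^\sigma$, $\sigma\in\Gal(\Qb/\Q)$, are defined up to
conjugacy. Proportions of conjugates are measured by the Haar probability measure
on the Galois group.

\begin{Theorem}\label{th2}
Let $\Gamma_0$ be a lattice and let $\rho_i\colon\Gamma_0\to\PSL(2,\C)$ be
representations which converge to the inclusion $\rho_0$ and whose images
$\Gamma_i$ are pairwise non-conjugate lattices. For every neighbourhood
$\mathcal N$ of $\rho_0$ there is $c>0$ such that, for all large $i$, at least a
proportion $c$ of the representations $\rho_i^\sigma$ are conjugate to elements of
$\mathcal N$.
\end{Theorem}

\begin{rmk}
In dimensions $n\ge4$ there are only finitely many lattices of bounded covolume in
$\mathrm{Isom}(\Hy^n)$, by Wang's theorem \cite{W}. In dimension $2$ the analogue
of Corollary~\ref{cor1} is false: the quadrilaterals with angles
$\pi/2,\pi/2,\pi/2,\pi/3$ are parametrized by two side lengths with
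$\sinh a\,\sinh b=1/2$, and they are quasi-arithmetic whenever $\sinh a\in\Q$. Thus
Borel's finiteness theorem holds for quasi-arithmetic hyperbolic lattices exactly
when $n\ge3$.
\end{rmk}

\begin{rmk}
Unlike the bounds in \cite{Be} and \cite{CF}, our constant $C(V)$ is not explicit.
It has to tend to infinity with $V$, as arithmetic groups show. We also stress
that only the second half of the argument of \cite{Be} is extended here. We do not
decide whether the fields of quasi-arithmetic Kleinian reflection groups have
bounded degree when the number of faces is unrestricted.
\end{rmk}

\section{Proof of the theorems}

\subsection{}\label{s:torus}

We first specialize (C). For a function $\varphi\colon\R^N\to\R$ which is a sum of
absolute values of linear forms, and a point $x\in\Gm^N(E)$ over a number field
$E$, put
\[
h_\varphi(x)=\sum_v\frac{[E_v:\Q_v]}{[E:\Q]}\,
\varphi(\log|x_1|_v,\dots,\log|x_N|_v).
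\]
The sum is over all places of $E$, and $|\cdot|_v$ extends the usual real or
$p$-adic absolute value. When $\varphi$ is the norm $\|\cdot\|_1$ we write $h(x)$.
This is twice the sum of the Weil heights of the coordinates.

\begin{Lemma}\label{lem1}
Let $Y$, $m$ and $F$ be as in {\rm(C)}, and let $f\colon Y\to\Gm^N$ be a morphism
over $F$. Let $\varphi=|\lambda_1|+\dots+|\lambda_m|$, where the $\lambda_l$ are
real linear forms on $\R^N$, and let $g=\varphi(\log|f|)$. Suppose that the
Monge--Amp\`ere measure $(dd^cg)^m$ gives positive mass to an open subset $\Omega$
of the smooth locus of $Y(\C)$. Let $(y_i)$ be a generic sequence such that
\begin{equation}\label{eq:small}
h_\varphi(f(y_i))\le\varepsilon_i\,h(f(y_i)),\qquad\varepsilon_i\to0.
\end{equation}
Then $h(f(y_i))$ is bounded, and the proportion of $\sigma\in\Gal(\Qb/\Q)$ with
$\sigma(y_i)\in\Omega$ has positive lower limit.
\end{Lemma}

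\begin{proof}
If a linear form $\lambda$ has integer coefficients, then $\lambda(\log|x|)=
\log|\chi(x)|$ for a monomial $\chi$. The functions $|\lambda(\log|f|_v)|$ are
then the Green functions of the pull-back by $\chi\circ f$ of the divisor
$[0]+[\infty]$ on $\mathbb P^1$ with its canonical metrics. This pull-back is nef.
Consequently $\|\cdot\|_1$ defines an adelic divisor $\overline H$ on $Y$, and
every sum of absolute values of rational linear forms defines a nef adelic divisor
on $Y$.

Approximate the $\lambda_l$ by rational forms. We obtain functions $\varphi_n$
with $|\varphi_n-\varphi|\le\frac1n\|\cdot\|_1$, and corresponding nef divisors
$\overline D_n$. They satisfy
\[
-\Big(\frac1n+\frac1{n'}\Big)\overline H\le\overline D_n-\overline D_{n'}\le
\Big(\frac1n+\frac1{n'}\Big)\overline H .
\]
As $\overline H$ is supported at the boundary of $Y$, the sequence
$(\overline D_n)$ is Cauchy in the boundary topology of \cite{YZ}. Its limit is a
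nef adelic divisor $\overline D$. Up to a common positive normalizing factor,
$h_{\overline D}=h_\varphi\circ f$ and $h_{\overline H}=h\circ f$.

The continuous plurisubharmonic functions $g_n=\varphi_n(\log|f|)$ converge to $g$
locally uniformly, so $(dd^cg_n)^m\to(dd^cg)^m$ weakly on the smooth locus
\cite{BT}. Thus $c_1(\overline D)^m=(dd^cg)^m$ there, with the appropriate
normalization of $dd^c$. Since $\deg D_n$ is the total mass of $(dd^cg_n)^m$,
\[
\deg D=\lim_n\deg D_n\ge\int_\Omega(dd^cg)^m>0 .
\]
So (C) applies. By (C)(i) and \eqref{eq:small}, for all large $i$,
\[
c_1h(f(y_i))-c_2\le h_\varphi(f(y_i))\le\varepsilon_i\,h(f(y_i)).
\]
Therefore $h(f(y_i))$ is bounded, and then $h_\varphi(f(y_i))\to0$. By (C)(ii), the
proportion of $\sigma\in\Gal(\Qb/F)$ with $\sigma(y_i)\in\Omega$ has positive lower
limit. This subgroup has finite index in $\Gal(\Qb/\Q)$.
\end{proof}

\subsection{}\label{s:variety}

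Until the end of \ref{s:equi} we work under the hypotheses of Theorem~\ref{th2},
and we discard finitely many $i$ whenever convenient. We identify $\PSL(2,\C)$
with the complex points of the affine $\Q$-group $\PGL(2)$, on which $\tr^2$ is a
regular function.

Choose loxodromic elements $\eta_1,\eta_2\in\Gamma_0$ without a common fixed
point. After conjugating by a convergent sequence of elements, we may assume for
all $i\ge0$ that $\rho_i(\eta_1)$ has repelling fixed point $0$ and attracting
fixed point $\infty$, and that $\rho_i(\eta_2)$ has attracting fixed point $1$.
Let $R\subset\Hom(\Gamma_0,\PGL(2))$ consist of the $\rho$ for which $\rho(\eta_1)$
fixes $0$ and $\infty$, and $\rho(\eta_2)$ fixes $1$. It is an affine algebraic set
defined over $\Q$. Each $\Gamma_i$ has a conjugate with algebraic entries, and the
fixed points of its elements are then algebraic. Hence $\rho_i\in R(\Qb)$.

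By (B), $\Gamma_0$ has $s\ge1$ cusps. For $1\le j\le s$ let $\gamma_j,\delta_j$ be
a basis of the group of translations of the $j$-th cusp. Let $Z\subset
R\times\Gm^{2s}$ be the set of points $(\rho,M_1,L_1,\dots,M_s,L_s)$ such that
\begin{equation}\label{eq:Z}
\tr^2\rho(\gamma_j^a\delta_j^b)=M_j^aL_j^b+2+M_j^{-a}L_j^{-b}
\qquad(1\le j\le s,\ \ a,b\in\Z).
\end{equation}
This is again an affine algebraic set over $\Q$. We write $f\colon Z\to\Gm^{2s}$
for the projection, and put $y_0=(\rho_0,1,\dots,1)\in Z$.

If $\rho$ is close to $\rho_0$, then $\rho(\gamma_j)$ and $\rho(\delta_j)$ have
lifts $A_j,B_j\in\SL(2,\C)$ close to the unipotent lifts of $\gamma_j$ and
$\delta_j$. Their commutator is $\pm I$ and is close to $I$, so they commute and
have a common eigenvector. The squares of the eigenvalues on this vector give a
solution $(M_j,L_j)$ of \eqref{eq:Z}. By the linear independence of the characters
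of $\Z^2$, the only other solution is $(M_j^{-1},L_j^{-1})$. In particular, the
$\rho_i$ lift to pairwise distinct points $y_i\in Z(\Qb)$, and $y_i\to y_0$.

Near $y_0$ we have the holomorphic functions $u_j=\log M_j$ and $v_j=\log L_j$,
which vanish at $y_0$. The following lemma is the familiar starting point of
Thurston's theory of Dehn surgery.

\begin{Lemma}\label{lem2}
Let $U$ be a small enough open neighbourhood of $y_0$ in $Z(\C)$, and let $y\in U$.
\begin{enumerate}
\item[\rm(i)] For each $j$, either $u_j(y)=v_j(y)=0$, or $u_j(y)$ and $v_j(y)$ are
linearly independent over $\R$.
\item[\rm(ii)] If $u_j(y)=0$ for all $j$, then $y=y_0$.
\item[\rm(iii)] If $u_j(y)\ne0$, then the representation $\rho$ underlying $y$
satisfies $\tr^2\rho(\gamma)\notin\R$ for some
$\gamma\in\{\gamma_j,\delta_j,\gamma_j\delta_j\}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) The matrix $A_j$ is not scalar and commutes with $B_j$. So the traceless part
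of $B_j$ is $\kappa_j$ times that of $A_j$, for a number $\kappa_j$ which depends
continuously on $\rho$. At $\rho_0$ it is the ratio $\tau_j\notin\R$ of the two
translations. Evaluating the traceless parts on a common eigenvector gives
\[
\sinh(v_j/2)=\kappa_j\sinh(u_j/2).
\]
Hence $u_j=0$ implies $v_j=0$. Otherwise $v_j/u_j$ is close to $\tau_j$, and so it
is not real.

(ii) In this case $A_j$ and $B_j$ are unipotent and $\kappa_j\notin\R$, so $\rho$
sends parabolic elements to parabolic elements. By (B) it is conjugate to
$\rho_0$. Since $\rho$ is close to $\rho_0$, the points $0,\infty,1$ are attracting
or repelling for $\rho(\eta_1),\rho(\eta_2)$ in the same way as for $\rho_0$. The
conjugating element therefore fixes these three points, and $\rho=\rho_0$.

(iii) We may assume that $|u_j|,|v_j|<1$ on $U$. For $|w|<\pi$, the number
$e^w+e^{-w}$ is real only if $w$ is real or purely imaginary. If this is the case
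for both $u_j$ and $v_j$, then by (i) one of them is real, the other is purely
imaginary, and neither is zero. Then $u_j+v_j$ is neither real nor purely
imaginary. Now apply \eqref{eq:Z}.
\end{proof}

From now on $U$ is as in Lemma~\ref{lem2}, and $y_i\in U\setminus\{y_0\}$ for all
$i\ge1$.

\subsection{}\label{s:slopes}

For every $i\ge1$ and every $j$ there is a pair of integers
$(a_{ij},b_{ij})\ne(0,0)$ such that
\begin{equation}\label{eq:fill}
M_j(y_i)^{a_{ij}}L_j(y_i)^{b_{ij}}=1 .
\end{equation}
Indeed, if $u_j(y_i)=0$ we take $(1,0)$. Otherwise $A_j$ and $B_j$ can be
diagonalized simultaneously, and $\rho_i(\gamma_j^a\delta_j^b)$ becomes the map
$z\mapsto M_j^aL_j^b\,z$. As $\Gamma_i$ is discrete, so is the subgroup of
$\C^\times$ generated by $M_j(y_i)$ and $L_j(y_i)$. It therefore has rank at most
one.

We pass to a subsequence twice. First we arrange that, for each $j$,
\[
\frac{(a_{ij},b_{ij})}{(a_{ij}^2+b_{ij}^2)^{1/2}}\longrightarrow
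(\alpha_j,\beta_j)\in\R^2\setminus\{0\}\qquad(i\to\infty).
\]
Then we choose a minimal Zariski closed subset $Y\subset Z$ over $\Qb$ which
contains infinitely many of the $y_i$, and we keep only those $y_i$. By minimality
$Y$ is irreducible and $(y_i)$ is generic in $Y$. Its dimension $m$ is positive,
and $y_0=\lim y_i$ lies in $Y$. Fix a non-real number field $F$ over which $Y$ is
defined.

Consider the holomorphic functions
\[
w_j=\alpha_ju_j+\beta_jv_j\qquad(1\le j\le s)
\]
on $Y(\C)\cap U$. By Lemma~\ref{lem2}(i) and (ii), their only common zero is $y_0$.
We claim that there are \emph{real} linear combinations
\[
z_l=\sum_{j=1}^s r_{lj}w_j\qquad(1\le l\le m)
\]
for which $y_0$ is an isolated common zero. Suppose that $z_1,\dots,z_{l-1}$ have
been chosen so that the germ of their zero set at $y_0$ has dimension at most
$m-l+1$. On each of its finitely many irreducible components of positive
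dimension, some $w_j$ is not identically zero. The real combinations which vanish
on that component thus form a proper subspace of $\R^s$. We choose $z_l$ outside
these subspaces. The zero set of $z_1,\dots,z_l$ then has dimension at most $m-l$
at $y_0$, and the claim follows by induction.

\subsection{}\label{s:equi}

Define linear forms on $\R^{2s}$ by
\[
\lambda_l(\xi_1,\xi_1',\dots,\xi_s,\xi_s')=\sum_{j=1}^s
r_{lj}(\alpha_j\xi_j+\beta_j\xi_j'),
\]
and put $\varphi=|\lambda_1|+\dots+|\lambda_m|$. We check the two hypotheses of
Lemma~\ref{lem1}.

By \eqref{eq:fill}, at every place $v$ the coordinates of $y_i$ satisfy
$a_{ij}\log|M_j|_v+b_{ij}\log|L_j|_v=0$. Hence
\[
\big|\alpha_j\log|M_j|_v+\beta_j\log|L_j|_v\big|\le
\varepsilon_i'\,\big(\big|\log|M_j|_v\big|+\big|\log|L_j|_v\big|\big),
\]
where $\varepsilon_i'\to0$ is the largest distance between a normalized vector
$(a_{ij},b_{ij})$ and its limit $(\alpha_j,\beta_j)$. Summing over the places gives
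\eqref{eq:small}, with $\varepsilon_i=\varepsilon_i'\sum_{l,j}|r_{lj}|$.

Since all the coefficients are real, on $Y(\C)\cap U$ we have
\[
g=\varphi(\log|f|)=|\re z_1|+\dots+|\re z_m| .
\]
The variety $Y$ has dimension $m$, and $y_0$ is isolated in its fibre under
$z=(z_1,\dots,z_m)$. So $z$ restricts to a finite branched covering from a
neighbourhood of $y_0$ in $Y(\C)\cap U$ onto a polydisc $\Delta$ centred at
$0\in\C^m$. Over the complement of a proper analytic subset of $\Delta$, the
source is smooth and the covering is unramified. A proper analytic subset of
$\Delta$ cannot contain $\Delta\cap(\sqrt{-1}\,\R)^m$. Thus there is an open set
$\Omega\subset U$ of smooth points of $Y(\C)$ which $z$ maps biholomorphically onto
an open set meeting $(\sqrt{-1}\,\R)^m$. In the coordinates $z$ on $\Omega$,
\[
(dd^cg)^m=m!\;dd^c|\re z_1|\wedge\dots\wedge dd^c|\re z_m|
\]
is a positive multiple of the Lebesgue measure on $(\sqrt{-1}\,\R)^m$. So $\Omega$
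has positive mass.

Lemma~\ref{lem1} now applies. The construction can be started from any
subsequence, so we have proved the following.

\medskip\noindent
$(*)$ \emph{Every subsequence of $(y_i)$ has a further subsequence along which
$h(f(y_i))$ is bounded and the proportion of $\sigma\in\Gal(\Qb/\Q)$ with
$\sigma(y_i)\in U$ has positive lower limit.}

\medskip\noindent
Taking $U$ so small that its projection to $R$ lies in $\mathcal N$, we obtain
Theorem~\ref{th2}.

\subsection{}\label{s:complex}

We turn to Theorem~\ref{th1}. If \eqref{eq:main} fails for some $V$, there are
lattices $\Gamma_i$ of covolume at most $V$ whose fields $k_i$ satisfy
$r_2(k_i)/n_{k_i}\to0$. As $r_2(k_i)\ge1$, we may take them pairwise non-conjugate.
By (A) we are in the setting of Theorem~\ref{th2}.

Since $y_i\ne y_0$, Lemma~\ref{lem2}(ii) gives an index $j$ with $M_j(y_i)\ne1$.
Then $M_j(\sigma(y_i))\ne1$ for every $\sigma$. If $\sigma(y_i)\in U$, it follows
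from Lemma~\ref{lem2}(iii) that
\[
\sigma\big(\tr^2\rho_i(\gamma)\big)=\tr^2\rho_i^\sigma(\gamma)\notin\R
\]
for some $\gamma\in\Gamma_0$. But $\tr^2\rho_i(\gamma)\in k_i$, so the restriction
of $\sigma$ to $k_i$ is not real. The proportion of all $\sigma$ with this last
property equals $2r_2(k_i)/n_{k_i}$. By $(*)$ it does not tend to $0$. This
contradiction proves \eqref{eq:main}.

\subsection{}\label{s:local}

Suppose next that infinitely many lattices of covolume at most $V$ satisfy (b).
By (A) and $(*)$ we may assume that they are the $\Gamma_i$ of Theorem~\ref{th2}
and that $h(f(y_i))$ is bounded. We may also assume that $u_j(y_i)\ne0$ for one
fixed $j$ and all $i$. We write $M,L,u,v$ for the values of $M_j,L_j,u_j,v_j$ at
$y_i$. By \eqref{eq:Z}, the field $k_i(M,L)$ has degree at most $4$ over $k_i$, so
its local degrees at $p$ are at most $4e$.

As $u$ and $v$ are independent over $\R$, the numbers $M$ and $L$ are not both
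roots of unity. Together with \eqref{eq:fill}, this shows that the group of pairs
$(a,b)\in\Z^2$ with $M^aL^b=1$ is infinite cyclic. Write a generator as $n(a,b)$,
with $n\ge1$ and $a,b$ coprime. Then $n(au+bv)$ is a non-zero multiple of
$2\pi\sqrt{-1}$. Since $u,v\to0$, we get
\[
n(|a|+|b|)\to\infty\qquad(i\to\infty).
\]
Choose integers $a',b'$ with $ab'-a'b=1$, and put $\zeta=M^aL^b$ and
$t=M^{a'}L^{b'}$. Then $\zeta$ is a root of unity of order $n$, and
\[
M=\zeta^{b'}t^{-b},\qquad L=\zeta^{-a'}t^{a}.
\]
Hence $t$ is not a root of unity. Its Weil height is therefore positive, and it is
at most $h(f(y_i))/(|a|+|b|)$.

If $n$ is unbounded, the fields $k_i(M,L)$ contain infinitely many roots of unity
$\zeta$. If $n$ is bounded, they contain numbers $t$ whose heights are positive and
tend to $0$. Both cases contradict (D). So only finitely many lattices of covolume
at most $V$ satisfy (b).

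Finally, (a) and \eqref{eq:main} give $n_k\le C(V)e$, which bounds all local
degrees. Thus the assertion for (a) follows from the one for (b), and
Theorem~\ref{th1} is proved.

\subsection{}

It remains to deduce the corollaries. Let $\Gamma$ be pseudo-arithmetic with
$\mu(\Gamma)\le V$, and let $E'$ be the field on the right of \eqref{eq:pseudo}.
An embedding of $E'$ is real as soon as its restriction to $E$ is real. So the
proportion of non-real embeddings of $E'$ is $2/[E:\Q]$, and for the subfield $k$
the proportion is no larger. By \eqref{eq:main}, $[E:\Q]\le C(V)$. A finite
extension of $\Q_3$ has four square classes, so the local degrees of $E'$ at $3$
are at most $4C(V)$, and the same holds for $k$. Theorem~\ref{th1}(b) now gives the
first assertion of Corollary~\ref{cor1}. The second follows, because the hyperbolic
Dehn fillings of a fixed orbifold have bounded volume.

A convex polyhedron of finite volume with at most $N$ faces has fewer than $2N$
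vertices, ideal ones included. Its boundary can therefore be cut into fewer than
$4N$ triangles. Coning from a vertex shows that its volume is less than $4N$ times
the volume of the regular ideal tetrahedron. For a Coxeter polyhedron, the
orientation preserving subgroup of the reflection group has twice this covolume.
A lattice has finite index in its normalizer in $\mathrm{Isom}(\Hy^3)$, so it
arises in this way from only finitely many polyhedra. Hence Corollary~\ref{cor2}
follows from Corollary~\ref{cor1}.

\end{document}
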